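\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newcommand\PP{\mathbb P}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\F{\mathbb F}
\newcommand\Aff{\mathbb A}
\newcommand\A{\mathcal A}
\newcommand\E{\mathcal E}
\newcommand\cO{\mathcal O}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\inv}{inv}

\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}

\title[The Hasse principle in Picard rank one]{Fano 4-folds of Picard rank one failing the Hasse principle}
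\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}\noindent
We show that a smooth Fano variety of geometric Picard rank one can fail the Hasse principle.
Our examples are 4-folds, built from a net of quadric surfaces, over any number field with a real place.
Each has an anticanonical divisor which also fails the Hasse principle.
This is a simply connected Calabi-Yau 3-fold of Picard rank one, with invariants $(H^3,c_2\cdot H,c_3)=(2,20,-44)$ predicted by van Enckevort and van Straten.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Statement of result}\label{statement}
We construct two smooth projective varieties $Y\subset X$ of geometric Picard rank one which have points everywhere locally, but no rational point.
The larger is a Fano 4-fold and the smaller is a Calabi-Yau 3-fold.
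To our knowledge it was open whether this could happen for a Fano variety of geometric Picard rank one, in any dimension.
Earlier work is discussed in Section \ref{back}. \medskip

We begin with $X$.
Let $L$ be the net of quadratic forms spanned by
\begin{equation}\label{net}
x_1x_4-x_2x_3,\qquad x_1x_2-x_3^2+2x_4^2,\qquad x_1^2-x_2^2+x_3x_4,
\end{equation}
and let $B_1,B_2,B_3$ be three more quadratic forms in the same variables.
Consider four traceless $2\times2$ matrices $A_i$ and three scalars $y_j$ satisfying
\begin{equation}\label{eqs}
\det(x_1A_1+\dots+x_4A_4)-y_1^2B_1-y_2^2B_2-y_3^2B_3\ \in\ L.
\end{equation}
These are seven quadratic equations on $\PP^{14}$.
We define $X$ to be the GIT quotient of their zero locus by $\PGL_2$, acting by conjugation.

\begin{thm*}
Let $k$ be a number field with a real place. There are forms $B_1,B_2,B_3$ over $k$ for which $X$ is a smooth Fano 4-fold with $\Pic X_{\bar k}=\Z\cdot K_X$, and
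$$
X(k_v)\ne\emptyset\ \text{ for every place }v,\qquad X(k)=\emptyset.
$$
\end{thm*}

The failure is due to a Brauer-Manin obstruction, coming from the generator of $\Br X_{\bar k}\cong\Z/2$.
Four is the lowest dimension in which a Fano variety of geometric Picard rank one can have such an obstruction.

The second example is the anticanonical divisor
$$
Y:=\{y_3=0\}\subset X.
$$

\begin{thm*}
The $B_j$ can be chosen so that, in addition, $Y$ is a smooth and geometrically simply connected Calabi-Yau 3-fold which fails the Hasse principle.
It has $\Pic Y_{\bar k}=\Z\cdot H$ and $\Br Y_{\bar k}\cong\Z/2$, with
$$
H^3=2,\qquad c_2\cdot H=20,\qquad c_3=-44.
$$
\end{thm*}

This has some content even over $\C$.
From monodromy calculations, van Enckevort and van Straten predicted a Calabi-Yau 3-fold of Picard rank one with these invariants \cite[Table 1, equation 271]{ES}.
We know of no earlier construction of one.

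\smallskip\noindent\textbf{Acknowledgements.}
The geometry here is modelled on the work of Ottem and Rennemo \cite{OR}.
We owe to them the idea of cutting a quotient by an orthogonal group down to a smooth Fano variety, and of reading off its Brauer group from the classifying space.

\smallskip\noindent\textbf{Conventions.}
We write $S\cong\Z^{10}$ for the lattice of quadratic forms in $x_1,\dots,x_4$, and $S_K=S\otimes K$.
A form over a field is called a \emph{square} if it is the square of a linear form, possibly zero, over the algebraic closure.
At a finite place $v$ we write $\cO_v$ for the integers of $k_v$ and $\F_v$ for the residue field.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Background}\label{back}
Here we explain where the examples come from.
The proofs in Sections \ref{first} and \ref{second} do not depend on this section.

\subsection*{The short version}
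A rational point of $X$ need not be represented by matrices over $k$.
In general the $A_i$ are pure quaternions in some quaternion algebra $D$, with the reduced norm in place of the determinant.

Every nonzero real member of $L$ has signature $(2,2)$.
If the $B_j$ are positive definite, the determinant in \eqref{eqs} therefore has at least two positive eigenvalues.
Real traceless matrices provide only one, so $D$ is ramified at the real place.

If $D$ is ramified at a finite place, then \eqref{eqs} degenerates there in one of two ways.
The net \eqref{net} is designed to rule out one of them, and the $B_j$ are chosen to rule out the other.
Over $\Q$ this leaves $D$ ramified at exactly one place, which is impossible.

\subsection*{The longer version}
Colliot-Th\'el\`ene conjectures that the Brauer-Manin obstruction is the only obstruction to the Hasse principle on smooth projective rationally connected varieties \cite[Conjecture 14.1.2]{CTS}.
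The classical failures on Fano varieties, such as those on cubic surfaces, come from the algebraic part $H^1(k,\Pic X_{\bar k})$ of the Brauer group.
This group vanishes when $\Pic X_{\bar k}=\Z$.
Only the transcendental part remains, which lies in
$$
\Br X_\C\ \cong\ H^3(X_\C,\Z)_{\mathrm{tors}}.
$$
It too vanishes for Fano hypersurfaces of dimension at least three, so they are expected to satisfy the Hasse principle.
Browning, Le Boudec and Sawin prove that over $\Q$ almost all of them do \cite{BLS}.

\subsection{Fano varieties with torsion}
No Fano variety of dimension at most three has torsion in $H^3$; see the introduction to \cite{OR}.
The first examples in higher dimension were found by Ottem and Rennemo.
They are linear sections of a double cover of the space of quadrics of rank at most four, and are relatives of the Artin-Mumford 3-fold \cite{AM}.
The double cover is a quotient of a projective space by $\SO(4)$.

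\subsection{Transcendental obstructions}
The first transcendental obstruction to the Hasse principle is due to Harari \cite{Ha}.
Hassett and V\'arilly-Alvarado found one on a K3 surface of Picard rank one \cite{HV}.
Like them, we use definiteness to make a class nonzero at every real point, and arrange for it to vanish at the finite places.
Recently Linh found transcendental obstructions on homogeneous spaces \cite{Li}.

The closest result to ours is that of Hashimoto, Honigs, Lamarche and Vogt \cite{HHLV}.
They study the Calabi-Yau 3-folds of Hosono and Takagi, which are sections of one of the $\SO(4)$ quotients above, and show that the Brauer class can obstruct weak approximation.
They also prove that it always vanishes at some real point, for topological reasons.
So the strategy of \cite{HV} cannot be applied to those varieties.

We use $\SO(3)\cong\PGL_2$ instead, and add the invariant variables $y_j$.
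These make the variety Fano, and they put a semidefinite term into \eqref{eqs}.
They also help at the finite places, where the fact that they enter only through their squares lets us neutralise bad primes by congruences.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{First example}\label{first}

\subsection{The quotient}
For now let $k$ be any subfield of $\C$, and let $L\subset S_k$ be any net whose discriminant is a smooth quartic curve
$$
C\subset\PP(L).
$$
The nonzero members of $L$ then have rank at least three.
To treat both examples at once we allow $n\le3$ variables $y_j$. Set
$$
U:=\Hom(k^4,\mathfrak{sl}_2)\oplus k^n,\qquad \Gamma:=\PGL_2\times\mathbb G_m,
$$
where $\PGL_2$ acts on $\mathfrak{sl}_2$ by conjugation and $\mathbb G_m$ scales $U$.
We write points of $U$ as $(\varphi,y)$, and put $q_\varphi:=\det\circ\,\varphi\in S_k$.

Let $R:=k[U]^{\PGL_2}$ and $P:=\Proj R$.
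By the first fundamental theorem for $\SO(3)$ \cite[Chapter II]{Wey}, the ring $R$ is generated by the $y_j$, the coefficients of $q_\varphi$, and the $3\times3$ minors of $\varphi$.
The squares of the minors are polynomials in the coefficients of $q_\varphi$.
Therefore $(q_\varphi,y^2)$ defines a finite morphism
\begin{equation}\label{finite}
P\longrightarrow\PP(S_k\oplus\Sym^2k^n).
\end{equation}
Let $P^\circ\subset P$ be the open set where either $\rk q_\varphi=3$, or $\rk q_\varphi\ge2$ and $y\ne0$.
Let $U^\circ\subset U$ be its preimage.

\begin{lem}\label{free}
The map $U^\circ\to P^\circ$ is a $\Gamma$-torsor, so $P^\circ$ is smooth of dimension $n+8$.
Over $\C$, the classifying map $P^\circ\to B\Gamma$ is an isomorphism on $\pi_i$ for $i\le2$.
\end{lem}

\begin{proof}
Suppose $(g,t)\in\Gamma$ fixes $(\varphi,y)\in U^\circ$.
If $y\ne0$ then $t=1$.
If $y=0$ then $\varphi$ is surjective, and again $t=1$ because $g$ has the eigenvalue $1$ on $\mathfrak{sl}_2$.
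So $g$ fixes a plane in $\mathfrak{sl}_2$ pointwise, which forces $g=1$.
All orbits in $U^\circ$ thus have the same dimension, so they are closed in $U^\circ$.
By Luna's slice theorem \cite{Lu} the quotient map is a torsor.

The complement of $U^\circ$ lies in $\{\rk\varphi\le2\}$, which has codimension two.
So $U^\circ(\C)$ is 2-connected, and the last claim follows from the homotopy exact sequence.
\end{proof}

The torsor gives $P^\circ$ a quaternion Azumaya algebra $\A$, with trace-free part $\E$, and a line bundle $\cO(H)$ of which the $y_j$ are sections.
The class $2H$ is the pullback of the hyperplane class under \eqref{finite}.

Given a quadratic map $B\colon k^n\to S_k$, define
$$
X(L,B):=\{q_\varphi-B(y)\in L\}\subset P.
$$
This is the preimage under \eqref{finite} of a linear subspace of codimension seven, and the general such subspace arises in this way.
Call $(L,B)$ \emph{regular} if $X(L,B)$ lies in $P^\circ$ and is cut out transversely by its seven equations.
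This is an open condition, since $P$ is proper.

We will mainly use diagonal maps
$$
B(y)=y_1^2B_1+\dots+y_n^2B_n.
$$
Call $(B_1,\dots,B_n)$ \emph{square-free} over a field $K$ if $\sum\beta_jB_j+z$ is not a square for any nonzero $(\beta,z)\in K^n\oplus L_K$.

\begin{lem}\label{general}
A general $(B_1,\dots,B_n)$ is square-free over $\bar k$ and gives a regular pair $(L,B)$.
\end{lem}

\begin{proof}
The nonzero squares form a 3-fold in $\PP^9$ which misses the plane $\PP(L)$.
So it misses a general $\PP^{n+2}$ containing $\PP(L)$, which is the first claim.
It follows that $\rk q_\varphi\ge2$ on $X(L,B)$.
Where $y=0$, the form $q_\varphi$ is a nonzero member of $L$ and so has rank three.
Hence $X(L,B)\subset P^\circ$.

On the locus $y\ne0$, the map $(\varphi,y,B_1,\dots,B_n)\mapsto q_\varphi-B(y)$ is a submersion.
Transversality there follows from generic smoothness.

At a point with $y=0$, the kernel of $\varphi$ is spanned by one vector $e$.
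The image of the derivative of $\varphi\mapsto q_\varphi$ is the hyperplane of forms vanishing at $e$.
The derivative of the discriminant at $q_\varphi$ is a multiple of $z\mapsto z(e)$.
As $C$ is smooth, some $z\in L$ has $z(e)\ne0$.
So the hyperplane surjects onto $S_k/L$, as required.
\end{proof}

\begin{prop}\label{geom}
Let $(L,B)$ be regular. Then $X=X(L,B)$ is smooth and projective of dimension $n+1$, the class $H$ is ample on $X$, and
$$
K_X=(2-n)H,\qquad H^{n+1}=2.
$$
If $n=2$ or $3$, then $X_\C$ is connected and simply connected, $\Pic X_\C=\Z\cdot H$, and $\Br X_\C\cong\Z/2$ is generated by $\A$.
\end{prop}

\begin{proof}
Ampleness follows from the finiteness of \eqref{finite}.
From the torsor and the seven equations we obtain the identity
\begin{equation}\label{tangent}
[T_X]=4[\E(H)]+n[\cO(H)]-[\E]-[\cO]-7[\cO(2H)]
\end{equation}
in K-theory.
Since $\det\E$ is trivial, $-K_X=(12+n-14)H$.

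By the proof of Lemma \ref{general}, the $y_j$ cut out a smooth curve in $X$ transversely.
The map $\varphi\mapsto q_\varphi$ takes it bijectively to $C$, because two surjections with the same $q_\varphi$ differ by an element of $\mathrm O(3)=\pm\SO(3)$.
So $2H$ has degree four on this curve, and $H^{n+1}=2$.

Now let $n\ge2$ and work over $\C$.
We use the Lefschetz theorem of \cite[Part II, Section 1.2]{GM}: given a quasi-finite map from a smooth connected $d$-fold to projective space, the inclusion of the preimage of a general linear subspace of codimension $c$ is an isomorphism on $\pi_i$ for $i<d-c$.
Thus $X\hookrightarrow P^\circ$ is an isomorphism on $\pi_i$ for $i\le2$ when $(L,B)$ is general.
The regular pairs give a smooth proper family over a connected base, so the same is true for all of them.

By Lemma \ref{free}, then, $X$ is connected and simply connected, and
$$
H_2(X,\Z)\ \cong\ H_2(B\Gamma,\Z)\ \cong\ \pi_1(\Gamma)\ =\ \Z/2\oplus\Z.
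$$
By universal coefficients, $H^2(X,\Z)=\Z\cdot H$, and the torsion in $H^3(X,\Z)$ is the group $\Z/2$ pulled back from $B\PGL_2$.
Finally $H^1(\cO_X)=H^2(\cO_X)=0$.
For $n=3$ this is Kodaira vanishing; for $n=2$ it follows from simple connectedness and Serre duality.
The exponential sequence now gives the Picard and Brauer groups.
\end{proof}

These two groups are the same over $\bar k$ as over $\C$.

We also need to describe the points of $X$ over a field $K\supset k$.
The fibre of $U^\circ$ over $p\in X(K)$ is a $\Gamma$-torsor.
By Hilbert's Theorem 90 it is determined by the quaternion algebra $D=\A|_p$.
Twisting by it replaces $(\mathfrak{sl}_2,\det)$ by the trace zero part $D^0$ with its reduced norm.
Therefore $p$ is represented by a $K$-linear map $\varphi\colon K^4\to D^0$ and a vector $y\in K^n$ with
\begin{equation}\label{point}
\Nrd\circ\,\varphi=B(y)+z,\qquad z\in L_K,\quad(y,z)\ne0.
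\end{equation}
Conversely any such $(D,\varphi,y)$ gives a $K$-point $p$ with $\A|_p\cong D$.
Scaling $(\varphi,y)$ by $K^\times$ does not change $p$.

\subsection{The net}
From now on $L\subset S$ is the lattice spanned by \eqref{net}. Its general member is
$$
Q=a(x_1x_4-x_2x_3)+(cx_1^2+bx_1x_2-cx_2^2)+(-bx_3^2+cx_3x_4+2bx_4^2).
$$
Notice that
\begin{equation}\label{restrict}
Q|_{x_1=x_4=0}=-cx_2^2-ax_2x_3-bx_3^2.
\end{equation}
So $L$ restricts isomorphically to the lattice of forms in $x_2,x_3$. In particular it is a direct summand of $S$.

\begin{lem}\label{netlem}
The net $L$ has the following properties.
\begin{enumerate}
\item Its discriminant curve $C$ is smooth over $\Q$.
\item Every nonzero member of $L_\R$ has signature $(2,2)$.
\item Let $\F'/\F$ be a quadratic extension of finite fields, with norm $N$, and let $\psi\colon\F^4\to\F'$ be a nonzero linear map. Then $N\circ\psi\notin L_\F$.
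\item The single form $x_1x_4$ is square-free over every field.
\end{enumerate}
\end{lem}

\begin{proof}
The polar form of $Q$ has matrix $M=\left(\begin{smallmatrix}M_1&aJ\\-aJ&M_2\end{smallmatrix}\right)$, where
$$
M_1=\begin{pmatrix}2c&b\\b&-2c\end{pmatrix},\qquad
M_2=\begin{pmatrix}-2b&c\\c&4b\end{pmatrix},\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
$$
Its determinant is
\begin{align*}
\det M&=a^4-10a^2bc+(b^2+4c^2)(8b^2+c^2)\\
&=(a^2-5bc)^2+4(2b^4+2b^2c^2+c^4).
\end{align*}
At a singular point of $C$, differentiating in $a$ gives $a=0$ or $a^2=5bc$.
Then $[b:c]$ is a multiple root of the binary quartic in the first or second line respectively.
Neither has a multiple root, which proves (1).

The second line shows that $Q$ is nondegenerate for all real $(a,b,c)\ne0$.
So its signature is constant on the connected set $L_\R\setminus\{0\}$. Comparing $Q$ with $-Q$ gives (2).

For (3), suppose $Q=N\circ\psi$.
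Then $Q\ne0$, its zeros in $\F^4$ form the linear subspace $\ker\psi$, and $\rk M\le2$.
We will use that the polar form of $N$ is nondegenerate in every characteristic.

Assume first that $a\ne0$.
Then $M$ has rank exactly two, so $\ker M=\ker\psi$.
The Schur complement of the block $aJ$ vanishes, which says that
$$
a^2J=M_2JM_1=\begin{pmatrix}-2(b^2+c^2)&3bc\\-7bc&-2(2b^2+c^2)\end{pmatrix}.
$$
In odd characteristic the diagonal entries give $b=c=0$, and so $a=0$.
In characteristic two we get $bc=a^2$.
Then the vector $(0,a,0,b)$ lies in $\ker M$, but $Q$ takes the nonzero value $ca^2$ on it.
Both cases are contradictions.

So $a=0$, and $Q$ is the sum of two nonzero binary forms.
The images under $\psi$ of the two coordinate planes are nonzero and mutually orthogonal, so they are lines.
Both binary forms therefore have discriminant zero:
$$
b^2+4c^2=0=c^2+8b^2.
$$
As $(b,c)\ne0$, the characteristic is odd and $bc\ne0$.
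Hence $Q=c\ell^2-b\ell'^2$ for independent linear forms $\ell,\ell'$ over $\F$.
But $4bc=(b+2c)^2$, so $Q$ is a product of two independent linear forms over $\F$.
Its zeros do not form a linear subspace, and this contradiction proves (3).

For (4), suppose $Q+\beta x_1x_4=(\sum\ell_ix_i)^2$.
In characteristic two a square has no cross terms, so $a=b=c=\beta=0$.
Otherwise compare coefficients to get
$$
\ell_1\ell_3=0,\qquad c=\ell_1^2=-\ell_2^2=2\ell_3\ell_4,\qquad b=-\ell_3^2=\tfrac12\ell_4^2=2\ell_1\ell_2.
$$
Either of $\ell_1=0$ and $\ell_3=0$ gives $b=c=0$. Then all the $\ell_i$ vanish, and so do $a$ and $\beta$.
\end{proof}

\subsection{Local points}
Now let $k$ be a number field with ring of integers $\cO_k$, and take $n=3$.
Suppose that $B_1,B_2,B_3\in S_{\cO_k}$ give a regular pair, and set $X=X(L,B)$.
We evaluate $\A$ on the local points of $X$, starting at the real places.

\begin{lem}\label{real}
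Let $v$ be a real place.
If the $B_j$ are all positive definite at $v$, then $\A$ is nonsplit at every point of $X(k_v)$.
If they are all negative definite, then it is split at every point.
In either case $X(k_v)$ contains a point with $y_3=0$.
\end{lem}

\begin{proof}
The reduced norm on $D^0$ has signature $(1,2)$ if $D$ is split, and $(3,0)$ if it is not.

Suppose the $B_j$ are positive definite.
Then the right hand side of \eqref{point} is positive definite on some plane.
This follows from Lemma \ref{netlem}(2) if $z\ne0$, and from $y\ne0$ otherwise.
So $D$ is not split.
If the $B_j$ are negative definite, then it is negative definite on some plane, so $D$ is split.

To find a point, fix a nonzero $z\in L_\R$ and consider $B_1+tz$ for $t\ge0$. For large $t$ it has signature $(2,2)$.
If $B_1$ is positive definite, the smallest eigenvalue therefore vanishes for some $t$.
The resulting form is semidefinite of rank at most three, so it is pulled back from a form of signature $(3,0)$.
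If $B_1$ is negative definite, the second largest eigenvalue vanishes for some $t$.
The resulting form has at most one positive and two negative eigenvalues, so it is pulled back from one of signature $(1,2)$.
In both cases we have solved \eqref{point} with $y=(1,0,0)$.
\end{proof}

Call a finite place $v$ \emph{harmless} if $B(y)+z$ is not a square for any nonzero $(y,z)\in\F_v^3\oplus L_{\F_v}$.
This holds if $(B_1,B_2,B_3)$ is square-free over $\F_v$, but it is weaker, and we will need the difference.

\begin{lem}\label{padic}
If $v$ is harmless, then $\A$ is split at every point of $X(k_v)$.
\end{lem}

\begin{proof}
Suppose \eqref{point} has a solution in which $D$ is the division algebra.
Let $\cO_D$ be its maximal order and $\Pi$ a uniformiser.
Then $\pi:=\Nrd\Pi$ is a uniformiser of $k_v$, and $\Pi^2\cO_D=\pi\cO_D$.
The residue field $\F':=\cO_D/\Pi$ is the quadratic extension of $\F_v$.
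The reduced norm and trace induce its norm $N$ and trace.

Scale $(\varphi,y)$ so that $\varphi(\cO_v^4)\subset\cO_D$ and $y\in\cO_v^3$, and so that they are not both divisible by $\pi$.
Then $z$ has integral coefficients, so it lies in $L\otimes\cO_v$ by \eqref{restrict}.

Modulo $\Pi$, the map $\varphi$ takes values in the trace zero part of $\F'$, which is a line.
So $\Nrd\circ\,\varphi$ reduces to a square.
Since $v$ is harmless, $y$ and $z$ are divisible by $\pi$.
Hence so is $\Nrd\circ\,\varphi$, and we can write $\varphi=\Pi\psi$ with $\psi(\cO_v^4)\subset\cO_D$.
The reduction $\bar\psi\colon\F_v^4\to\F'$ is nonzero, because $\varphi$ is not divisible by $\pi$.

Dividing \eqref{point} by $\pi$ gives
$$
z/\pi=\Nrd\circ\,\psi-B(y)/\pi.
$$
As $B(y)$ is divisible by $\pi^2$, this reduces to $N\circ\bar\psi\in L_{\F_v}$, contradicting Lemma \ref{netlem}(3).
\end{proof}

\begin{lem}\label{soluble}
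Let $v$ be a finite place. Suppose that $C(k_v)\ne\emptyset$, or that $B_1\equiv x_1x_4$ modulo $v$.
Then $X(k_v)$ contains a point with $y_3=0$.
\end{lem}

\begin{proof}
A point of $C(k_v)$ is a member of $L_{k_v}$ of rank three.
Every nondegenerate ternary form is similar to the reduced norm on some $D^0$, so we get a solution of \eqref{point} with $y=0$.

In the second case we solve $q_\varphi-z=B_1$ over $\cO_v$, which gives a point with $y=(1,0,0)$.
Modulo $v$ there is the solution
$$
\varphi=\begin{pmatrix}0&x_1\\-x_4&0\end{pmatrix},\qquad z=0.
$$
Here the derivative in $\varphi$ has image the forms in the ideal $(x_1,x_4)$.
By \eqref{restrict} these span $S_{\F_v}$ together with $L_{\F_v}$, so Hensel's lemma applies.
\end{proof}

\subsection{Choosing the forms}
It remains to make every finite place harmless.
There is no difficulty at any one place.

\begin{lem}\label{small}
Over every finite field $\F$ there is a square-free triple with $B_1=x_1x_4$.
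\end{lem}

\begin{proof}
Up to scale there are $|\PP^3(\F)|$ nonzero squares in $S_\F$.
By Lemma \ref{netlem}(4) they all have nonzero image in the 6-dimensional space $S_\F/(L_\F+\F B_1)$.
Since $|\PP^3(\F)|<|\PP^5(\F)|$, we can choose $B_2$ spanning a line there which contains none of them.
Now divide by $B_2$ and repeat, using $|\PP^3(\F)|<|\PP^4(\F)|$.
\end{proof}

Failing to be square-free has codimension two for pairs, but only codimension one for triples.
So we will choose $B_1,B_2$ by a sieve, and treat $B_3$ separately.
The sieve is a standard form of the Chinese remainder theorem, going back to Ekedahl \cite{Ek}.
We include the proof by lines, as in \cite{CX}, in order to keep track of signs.

By a \emph{cone} we mean a nonempty open convex cone in $(k\otimes_\Q\R)^r$ which is stable under multiplication by totally positive elements of $k$.
Any coset of a finite index subgroup of $\cO_k^r$ meets a cone in a Zariski dense subset of $\Aff^r_k$, because the intersection contains arbitrarily large grids.

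\begin{lem}\label{sieve}
Let $Z\subset\Aff^r_{\cO_k}$ be closed, with $Z_k$ of codimension at least two.
Let $\Sigma$ be a finite set of finite places, containing the finitely many $v$ with $Z(\F_v)=\F_v^r$.
Fix a cone $\Omega$ and a dense open set $W\subset\Aff^r_k$.
Then there is a point of $\cO_k^r\cap\Omega\cap W$ which has any prescribed reductions at the places in $\Sigma$, and which lies outside $Z$ modulo every other finite place.
\end{lem}

\begin{proof}
Choose $p\in\cO_k^r\cap\Omega\cap W$ outside $Z_k$, with the prescribed reductions.
The set $T$ of places $v\notin\Sigma$ at which $p$ reduces into $Z$ is finite.

Next choose $u\in\cO_k^r\cap\Omega$ which vanishes modulo each $v\in\Sigma$, and such that $p+u$ lies outside $Z$ modulo each $v\in T$.
The $u$ for which the line $p+tu$ meets $Z_{\bar k}$ lie in a subvariety of dimension at most $r-1$, so we may assume that it does not.
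Then the line meets $Z$ only over a finite set $T'$ of places.

Take a totally positive $t\in\cO_k$ which is $1$ modulo each $v\in T$ and $0$ modulo each $v\in T'\setminus T$.
Avoiding finitely many $t$, we also have $p+tu\in W$. This is the required point.
\end{proof}

\begin{prop}\label{choice}
Let $w$ be a real place of $k$. There are $B_1,B_2,B_3\in S_{\cO_k}$ such that
\begin{enumerate}
\item both $(B_1,B_2,B_3)$ and $(B_1,B_2)$ give regular pairs;
\item the $B_j$ are positive definite at $w$ and negative definite at the other real places;
\item $B_1\equiv x_1x_4$ modulo every finite place $v$ with $C(k_v)=\emptyset$;
\item every finite place is harmless.
\end{enumerate}
\end{prop}

\begin{proof}
Let $W\subset S_k^3$ be the open set of triples which satisfy (1) and are square-free over $\bar k$.
It is dense by Lemma \ref{general}.
Let $\Omega$ be the cone of forms with the signs in (2).

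Let $Z\subset\Aff^{20}_{\cO_k}$ be the locus of pairs $(B_1,B_2)$ which are not geometrically square-free.
The squares form a closed subset of $\Aff^{10}_{\cO_k}$, as $\ell\mapsto\ell^2$ is a finite map.
So $Z$ is closed, being the projection of
$$
\big\{([\beta_1:\beta_2:z],B_1,B_2)\ :\ \beta_1B_1+\beta_2B_2+z\text{ is a square}\big\}\ \subset\ \PP^4\times\Aff^{20}.
$$
On this set $(\beta_1,\beta_2)\ne0$, since $L$ contains no nonzero square.
Over $k$ its fibres over $\PP^4$ therefore have codimension six, and $Z_k$ has codimension at least two.

Choose a finite set $\Sigma$ as in Lemma \ref{sieve}, large enough that for every finite $v\notin\Sigma$,
\begin{enumerate}
\item[(a)] $C(k_v)\ne\emptyset$, and
\item[(b)] for any subset $I\subset\F_v$ with $|I|\le16$, there is an $m\in\F_v$ such that $\beta-m$ is a quadratic nonresidue for all $\beta\in I$.
\end{enumerate}
This is possible by Weil's bounds \cite{Wei}.
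They give points on the smooth reductions of $C$ over large fields, which lift by Hensel's lemma.
In odd characteristic they also show that the number of $m$ in (b) is $2^{-|I|}|\F_v|+O(|\F_v|^{1/2})$, with an absolute constant.

At each $v\in\Sigma$ prescribe the reductions given by Lemma \ref{small}.
Apply Lemma \ref{sieve} to the cone $\Omega^2$ and the image of $W$ in $S_k^2$.
We obtain $B_1,B_2\in\Omega$ with these reductions, forming a square-free pair over $\overline\F_v$ for every finite $v\notin\Sigma$.
Then choose any $B_3\in S_{\cO_k}\cap\Omega$ with the prescribed reductions such that $(B_1,B_2,B_3)\in W$.
Conditions (1)--(3) now hold, and the places in $\Sigma$ are harmless.

The triple is square-free over $\bar k$, so the set $T$ of finite places $v\notin\Sigma$ where it is not square-free over $\overline\F_v$ is finite.
Fix $v\in T$.
The map
$$
\ell\ \longmapsto\ \ell^2\ \bmod\ L+\langle B_1,B_2\rangle
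$$
is given by quadrics in four variables with no nontrivial common zero over $\overline\F_v$.
By B\'ezout's theorem its fibres have at most 16 points.
In an equation
\begin{equation}\label{bad}
\beta_1B_1+\beta_2B_2+B_3+z=\ell^2,
\end{equation}
the form $\ell$ lies in the fibre over $B_3$, and it determines $\beta_1$.
So at most 16 values $\beta_1\in\F_v$ occur.
By (b) there is an $m_v\in\F_v$ making every $\beta_1-m_v$ a nonresidue.

Choose a totally positive $m\in\cO_k$ which is $m_v$ modulo each $v\in T$ and $0$ modulo each $v\in\Sigma$.
Avoiding finitely many $m$, the triple
$$
(B_1,\ B_2,\ B_3+mB_1)
$$
still lies in $W$.
It satisfies (1)--(3), and it is square-free over $\F_v$ for all finite $v\notin T$, because its span is unchanged.

Finally let $v\in T$, and suppose that
$$
(y_1^2+my_3^2)B_1+y_2^2B_2+y_3^2B_3+z
$$
is a square, with $y$ and $z$ defined over $\F_v$.
If $y_3=0$, then $(y,z)=0$ since $(B_1,B_2)$ is square-free.
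Otherwise we may scale to $y_3=1$.
We then have \eqref{bad} with $\beta_1-m_v=y_1^2$, contrary to the choice of $m_v$.
So $v$ is harmless.
\end{proof}

\begin{proof}[Proof of the first theorem]
Take the $B_j$ of Proposition \ref{choice}.
By Proposition \ref{geom} with $n=3$, the variety $X$ is a smooth Fano 4-fold whose geometric Picard group is generated by $-K_X=H$.
It has points over every completion, by Lemmas \ref{real} and \ref{soluble}.
By Lemmas \ref{real} and \ref{padic}, any collection of points $p_v\in X(k_v)$ satisfies
$$
\sum_v\inv_v\A|_{p_v}\ =\ \inv_w\A|_{p_w}\ =\ \tfrac12\ \in\ \Q/\Z.
$$
The local invariants of a quaternion algebra over $k$ sum to zero, so $X(k)=\emptyset$.
\end{proof}

\begin{rmk}
In the proof of Proposition \ref{choice} we may replace $W$ by any smaller dense open set.
So the triples giving counterexamples are Zariski dense in $S_k^3$.
\end{rmk}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

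\section{Second example}\label{second}

Keep the forms of Proposition \ref{choice}.
The divisor $Y=\{y_3=0\}$ in $X$ is the variety
$$
Y=X(L,\ y_1^2B_1+y_2^2B_2)
$$
attached to a regular pair with $n=2$.
By Proposition \ref{geom} it is a smooth, geometrically simply connected 3-fold with trivial canonical bundle.
It has $\Pic Y_{\bar k}=\Z\cdot H$, $\Br Y_{\bar k}\cong\Z/2$ and $H^3=2$.

The local points found in Lemmas \ref{real} and \ref{soluble} lie on $Y$, while $Y(k)\subset X(k)$ is empty.
So $Y$ fails the Hasse principle.
To finish the proof of the second theorem we compute its Chern numbers.

\begin{prop}
For any regular pair with $n=2$, the 3-fold $Y=X(L,B)$ has
$$
h^0(\cO_Y(H))=2,\qquad c_2\cdot H=20,\qquad c_3=-44.
$$
In particular $h^{1,1}(Y)=1$ and $h^{2,1}(Y)=23$.
\end{prop}

\begin{proof}
The invariants of a reductive group acting linearly on a polynomial ring form a Cohen-Macaulay ring \cite{HR}.
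So $R$ is Cohen-Macaulay, of dimension 11.
Its quotient $\overline R$ by the seven equations of $Y$ has dimension four, so it too is Cohen-Macaulay.
Therefore $H^0(\cO_Y(H))$ is the degree one part of $\overline R$, which has basis $y_1,y_2$.
Kodaira vanishing and Riemann-Roch now give
$$
2=\frac{H^3}6+\frac{c_2\cdot H}{12},
$$
and so $c_2\cdot H=20$.

The bundle $\E$ is self-dual, so its Chern character on $Y$ is $3+e$ for a class $e\in H^4(Y_\C,\Q)$.
Since $c_1(Y)=0$, taking Chern characters in \eqref{tangent} yields
$$
-c_2=3e-7H^2,\qquad \tfrac12c_3=4e\cdot H-7H^3.
$$
The first equation gives $e\cdot H=-2$, and the second then gives $c_3=-44$.
\end{proof}

\begin{rmk}
The value of $h^{2,1}$ agrees with a count of parameters.
The net $L$ depends on 21 of them, and the map $B\colon\Sym^2\C^2\to S_\C/L$ on another 21.
Subtracting the dimension 19 of $(\mathrm{GL}_4\times\mathrm{GL}_2)/\mathbb G_m$ leaves 23.
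\end{rmk}

\begin{rmk}
The real place $w$ is essential to our argument, since it is the only place where we can force $\A$ to be nonsplit.
We do not know whether the two theorems hold over totally imaginary number fields.
\end{rmk}

\end{document}
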